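\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,cite}
\usepackage[mathscr]{euscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\DeclareMathOperator{\curl}{curl}

\title[Allen-Cahn equation with mobility and white noise]
{Stochastic Allen-Cahn equation with mobility and white noise: universality of the $\Phi^4_d$ dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stochastic Allen-Cahn equation with a non-constant mobility and space-time white noise, discretized so that the lattice $\Phi^4$ measure is reversible. This quasilinear equation is scaling critical for $d=2$ and supercritical for $d=3$. In both dimensions, with no smallness assumption on the mobility, we prove that its continuum limit in equilibrium is the dynamical $\Phi^4_d$ model with a constant mobility, given by a Gaussian harmonic mean. For $d=3$ the same holds for every reversible diffusion with a translation covariant, uniformly elliptic mobility matrix of finite range, and the constant is given by a Green-Kubo formula. These results follow from a comparison of the Markov semigroups in operator norm, which is uniform in the volume and in time and also determines the ratio of the spectral gaps.
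\end{abstract}

\keywords{Singular stochastic PDEs, Allen-Cahn equation, Universality, Non-gradient systems}

\maketitle

\section{Introduction}
\label{sec:1}

The Allen-Cahn equation with thermal noise, known in physics as model A \cite{HH}, describes the relaxation of a non-conserved order parameter. In its general form it contains a mobility $\sigma>0$, which depends on the order parameter and, by the Onsager prescription, also fixes the intensity of the noise,
\begin{equation}
\label{i.1}
\rmd u=\sigma(u)\big(\Delta u-W'(u)\big)\,\rmd t+\sqrt{2\sigma(u)}\;j*\rmd\alpha\;.
\end{equation}
Here $W$ is a double well potential, $\alpha$ is a cylindrical Wiener process, and $j$ is a convolution kernel. Bertini, Butt\`a, and Pisante \cite{BBP} proved that \eqref{i.1} is well posed on the torus $\bb T^d$, $d\le3$, when $j\in H^1$. One of their motivations is that a non-constant mobility should produce a non-trivial transport coefficient in scaling limits, as predicted for interface motions in \cite{S}. They also observe that critical fluctuations call for a case outside their theorem, namely a quartic potential and space-time white noise. The purpose of this paper is to analyze that case for $d\ge2$ and to compute the corresponding transport coefficient.

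For constant mobility, the white noise equation is the dynamical $\Phi^4_d$ model. It was solved in \cite{AR,DD} for $d=2$ and in \cite{Hairer,MW3} for $d=3$, and its lattice approximations converge \cite{HM,ZZ}. The model is known to be universal in several respects. It is the limit of Ising-Kac dynamics \cite{MW2,GMW} and of reaction-diffusion equations with general potentials and smoothing mechanisms \cite{HX,FG,EX}, and it is stable under periodic homogenization \cite{CX1,CX2}. In all these works the principal part of the microscopic equation is linear, and the nonlinearity is small at the microscopic scale.

A non-constant mobility destroys both features. The solution theories for quasilinear singular equations \cite{OW,BDH,GeH} concern subcritical problems whose solutions are functions, which for white noise means $d=1$. For $d\ge2$ the solution is a distribution. Zooming in to a scale $\ell$ turns $\sigma(u)$ into $\sigma(\ell^{1-d/2}u)$, so the equation is critical for $d=2$ and supercritical for $d=3$. Fluctuation limits have been obtained for other equations of these types, such as nonlinear heat equations with weak noise \cite{GL,DG} and Burgers type equations with a Gaussian invariant measure \cite{CGT,CMT,CKM}, and in those works the limit is a linear equation. We are not aware of any result on the white noise limit of \eqref{i.1} for $d\ge2$ and non-constant $\sigma$.

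We regularize the equation on a grid of mesh $\eps$,
\begin{equation}
\label{i.2}
\rmd u=\Big[\sigma(u)\big(\Delta_\eps u-g_0u^3-m_\eps u\big)+\eps^{-d}\sigma'(u)\Big]\rmd t+\sqrt{2\eps^{-d}\sigma(u)}\;\rmd\beta\;,
\end{equation}
where $g_0>0$, $m_\eps$ is the usual renormalized mass, and the $\beta(x)$ are independent Brownian motions. The term $\eps^{-d}\sigma'(u)$ is forced by reversibility with respect to the lattice $\Phi^4_d$ measure. We prove that, for $d=2,3$ and any $\sigma$ bounded away from zero and infinity, the stationary solution of \eqref{i.2} is asymptotic to the dynamical $\Phi^4_d$ model with the constant mobility
\begin{equation}
\label{i.3}
\bar\sigma_\eps=\Big(\mathbf E\,\frac1{\sigma(\sqrt{c_\eps}\,Z)}\Big)^{-1}\;.
\end{equation}
Here $Z$ is a standard Gaussian variable and $c_\eps$ is the divergent variance of the free field at one site.

This is a consequence of a stronger statement, in the spirit of the dynamic universality hypothesis of \cite{HH}. For $d\ge3$ and weak bare coupling, all reversible diffusions which are local, translation covariant, and uniformly elliptic have asymptotically the same Markov semigroup, up to a change of the unit of time. The error is measured in operator norm and is uniform in the volume and over all large times. No mixing property of the Gibbs measure is used, so the comparison remains valid at the phase transition of the $\Phi^4_d$ theory and in the two-phase region.

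The proofs rest on the Bochner formula for vector fields, which was brought into statistical mechanics by Helffer and Sj\"ostrand \cite{HS} and applied to homogenization by Naddaf and Spencer \cite{NS}. Its usual applications require a convex Hamiltonian, whereas here the Hessian is only bounded below by $m_\eps\approx-3g_0c_\eps$. Our main observation is that this divergence is cancelled, to leading order, by an uncertainty principle. Under a law with small Fisher information relative to the Gibbs measure, the second moment of the field at one site is essentially at least $c_\eps$, and equality forces the field to be Gaussian. The same constant $c_\eps$ appears in the counterterm. As a result, the slow modes of the dynamics see the Gaussian free field at the scale of the grid, and the mobility can be averaged with respect to it.

\section{Notation and results}
\label{sec:2}

We work in lattice units until the continuum limit is taken. Let $d\ge2$, $N\ge3$, and $\Lambda=(\bb Z/N\bb Z)^d$. For $f\in\bb R^\Lambda$ we write $|f|$ for the Euclidean norm, $(\Delta f)_x=\sum_{|y|=1}(f_{x+y}-f_x)$, and $|\nabla f|^2=-f\cdot\Delta f$. Configurations $\varphi\in\bb R^\Lambda$ are extended periodically to $\bb Z^d$, and $(\tau_x\varphi)_y=\varphi_{x+y}$. We denote by $G_\mu(x)$ the kernel of $(\mu-\Delta)^{-1}$ on $\bb Z^d$, and set $G=G_0$ when $d\ge3$.

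Given $g>0$, $r\in\bb R$, and a potential $W$, the Gibbs measure is the probability $\nu\propto e^{-H}\rmd\varphi$ on $\bb R^\Lambda$, where
\begin{equation}
\label{H}
H(\varphi)=\frac12|\nabla\varphi|^2+\sum_{x\in\Lambda}V(\varphi_x)\;,\qquad V(u)=gW(u)+\frac r2u^2\;.
\end{equation}
We write $\bb E$ for the expectation under $\nu$, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ for the scalar product and the norm in both $L^2(\nu)$ and $L^2(\nu;\bb R^\Lambda)$. Let $\partial_x=\partial/\partial\varphi_x$, with adjoint $\partial_x^*=-\partial_x+\partial_xH$, and let $DF=(\partial_xF)_{x\in\Lambda}$ and $D^*\omega=\sum_x\partial_x^*\omega_x$.

Fix $\kappa\in(0,1]$. A \emph{mobility} is a smooth function $a=(a_{xy}(\varphi))$ with values in the symmetric matrices, such that $\kappa\le a\le\kappa^{-1}$. The only diffusion with covariance $2a$ for which $\nu$ is reversible is
\begin{equation}
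\label{sde}
\rmd\varphi_x=\sum_y\big(\partial_ya_{xy}-a_{xy}\partial_yH\big)\,\rmd t+\sum_y\big(\sqrt{2a}\,\big)_{xy}\,\rmd\beta_y\;.
\end{equation}
Its generator is $-A_a$, where $A_a=D^*aD$, and we set $A=D^*D$. Since the metric $a^{-1}$ is complete and $\nu$ is finite, the diffusion does not explode and $A_a$ is essentially self-adjoint on $C_c^\infty$, see \cite[Chap.~11]{Gr}. The potentials considered below grow at least quartically, so $A_a$ has discrete spectrum $0=\lambda_0(A_a)<\lambda_1(A_a)\le\cdots$.

Let
\begin{equation}
\label{rho}
\rho=\begin{cases}\frac1{4\pi}\log\frac1g&\text{if }d=2\;,\\ G(0)&\text{if }d\ge3\;,\end{cases}
\qquad
\delta_g=\begin{cases}\frac{\log\log(1/g)}{\log(1/g)}&\text{if }d=2\;,\\ g^{1/4}&\text{if }d\ge3\;,\end{cases}
\qquad \theta=g\rho\;,
\end{equation}
and let $W_4(u)=\frac14u^4-\frac32\rho u^2$ be the Wick ordered quartic potential. The first result concerns the \emph{on-site} mobilities $a_{xy}=\sigma(\varphi_x)\delta_{xy}$, for which we write $A_\sigma$.

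\begin{theorem}
\label{t:1}
Let $d\ge2$. There exist $C,\delta_*>0$, depending only on $d$ and $\kappa$, with the following property. Let $W=W_4$, $g\le\delta_*$, $\delta\in[\delta_g,\delta_*]$, and $r\ge-\delta\theta$. Given $\sigma\in C^\infty(\bb R;[\kappa,\kappa^{-1}])$, define $\bar\sigma$ by $1/\bar\sigma=\mathbf E\big[1/\sigma(\sqrt\rho\,Z)\big]$. Then, for all $N\ge3$, $t>0$, and $n\ge1$,
\begin{align}
\label{t1a}
\big\|e^{-tA_\sigma}-e^{-\bar\sigma tA}\big\|_{L^2(\nu)\to L^2(\nu)}&\le C\Big(\delta+\frac1{\theta t}\Big)^{1/2}\;,\\
\label{t1b}
\Big|\frac{\bar\sigma\lambda_n(A)}{\lambda_n(A_\sigma)}-1\Big|&\le C\Big(\delta+\frac{\lambda_n(A)}\theta\Big)^{1/2}\;.
\end{align}
\end{theorem}

For $d\ge3$ we can treat general potentials and general local mobilities. A cylinder function is a function on $\bb R^{\bb Z^d}$ which depends on finitely many coordinates.

\begin{assumption}[Assumptions on $W$ and $a$]$~$
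\label{a:1}
\begin{enumerate}
\item $W\in C^\infty(\bb R)$, $W''$ has at most polynomial growth, and $W''(u)\ge u^2/C-C$ for some $C>0$.
\item The function $c\mapsto\mathbf E\,W''(c+\sqrt\rho\,Z)$ vanishes at $c=0$ and is strictly positive elsewhere.
\item $a=(a_{xy})_{x,y\in\bb Z^d}$ is a symmetric matrix of smooth cylinder functions, with $a_{xy}=a_{0,y-x}\circ\tau_x$ and $a_{0y}=0$ for all but finitely many $y$. Moreover, $\kappa\le a(\varphi)\le\kappa^{-1}$ on $\ell^2(\bb Z^d)$.
\end{enumerate}
\end{assumption}

Item (2) says that the averaged potential is critical, and it holds for $W_4$. For large $N$, item (3) defines a mobility on $\Lambda$ by periodicity. Let $\gamma$ be the Gaussian free field on $\bb Z^d$, with mean zero and covariance $G$. Let $\ms C$ be the set of smooth cylinder functions whose derivatives of every positive order are bounded. For $p\in\ms C$ the sum $w_p=\sum_y\partial_0(p\circ\tau_y)$ is finite, and we define the effective mobility by the Green-Kubo variational formula
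\begin{equation}
\label{gk}
\bar a=\inf\Big\{\sum_y\gamma\big(a_{0y}\,w_p\,(w_p\circ\tau_y)\big)\colon\;p\in\ms C\,,\;\gamma(w_p)=1\Big\}\;.
\end{equation}
Then $\bar a\in[\kappa,\kappa^{-1}]$, see Appendix~\ref{app:a}. For an on-site mobility, the Cauchy-Schwarz inequality shows that the optimal $w_p$ is proportional to $1/\sigma(\varphi_0)$, so that $\bar a=\bar\sigma$.

\begin{theorem}
\label{t:2}
Let $d\ge3$ and let $W$ and $a$ satisfy Assumption~\ref{a:1}. For each $s>0$ there exists $\delta>0$ such that, if $g\le\delta$, $|r|\le\delta g$, and $N\ge1/\delta$, then
\[
\sup_{t\ge1/(\delta g)}\big\|e^{-tA_a}-e^{-\bar atA}\big\|_{L^2(\nu)\to L^2(\nu)}\le s\;,
\]
and $\big|\bar a\lambda_n(A)/\lambda_n(A_a)-1\big|\le s$ for every $n\ge1$ such that $\lambda_n(A)\le\delta g$.
\end{theorem}

We now pass to the continuum. Let $d\in\{2,3\}$ and $g_0>0$, and set
\begin{equation}
\label{scal}
\eps=N^{-1}\,,\quad W=W_4\,,\quad g=g_0\eps^{4-d}\,,\quad c_\eps=\eps^{2-d}\rho\,,\quad r=\eps^2(m_\eps+3g_0c_\eps)\;.
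\end{equation}
The masses $m_\eps$ are those used for the lattice approximation with constant mobility, and they are recalled in Section~\ref{sec:6}. As in \cite{HM}, for $d=3$ we take $\eps$ dyadic. The rescaled field $u^\eps_t(\eps x)=\eps^{1-d/2}\varphi_x(t/\eps^2)$ is identified with the measure $\eps^d\sum_xu^\eps_t(\eps x)\delta_{\eps x}$ on $\bb T^d$. We regard it as an element of $\mc X=C([0,T];H^{-\bar s}(\bb T^d))$, with $T>0$ and $\bar s>d/2$ fixed, and we denote by $\nu_\eps$ its equilibrium law. For the on-site mobility $\sigma(\eps^{1-d/2}\varphi_x)$, equation \eqref{sde} becomes \eqref{i.2}. Finally, $\Phi$ denotes the stationary dynamical $\Phi^4_d$ model on $\bb T^d$ with unit mobility, formally
\[
\rmd\Phi=\big(\Delta\Phi-g_0\Phi^3+\infty\,\Phi\big)\,\rmd t+\sqrt2\,\rmd\alpha\;.
\]

\begin{theorem}
\label{t:3}
Consider one of the following two cases.
\begin{itemize}
\item[i)] $d\in\{2,3\}$ and $u^\eps$ solves \eqref{i.2}, where $\sigma\in C^\infty(\bb R;[\kappa,\kappa^{-1}])$ may depend on $\eps$ in any way, and the numbers $\bar\sigma_\eps$ in \eqref{i.3} converge to some $\bar a$.
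\item[ii)] $d=3$ and $u^\eps$ is the rescaled solution of \eqref{sde}, where $a$ satisfies item (3) of Assumption~\ref{a:1}, and $\bar\sigma_\eps:=\bar a$ is given by \eqref{gk}.
\end{itemize}
If $u^\eps_0$ has law $\nu_\eps$, then $u^\eps$ converges in law in $\mc X$ to $(\Phi_{\bar at})_{t\in[0,T]}$ as $\eps\to0$.

Moreover, let $\mathbf E^\eps_u$ be the expectation for the process started at $u$, and let $\bar{\mathbf E}^\eps_u$ be the one for the process with constant mobility $\bar\sigma_\eps$. Then, for each bounded continuous $\Psi\colon\mc X\to\bb R$,
\begin{equation}
\label{quen}
\lim_{\eps\to0}\int\big|\mathbf E^\eps_u\Psi-\bar{\mathbf E}^\eps_u\Psi\big|^2\,\nu_\eps(\rmd u)=0\;.
\end{equation}
\end{theorem}

Since $c_\eps\to\infty$, a fixed mobility $\sigma$ with limits $\sigma_\pm$ at $\pm\infty$ gives $\bar a=2\sigma_+\sigma_-/(\sigma_++\sigma_-)$. A periodic one gives its harmonic mean over a period. By \eqref{quen}, the two dynamics also have the same limits for all initial laws whose densities with respect to $\nu_\eps$ are uniformly integrable.

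The constants in Theorems~\ref{t:1} and \ref{t:2} do not depend on the volume, and the conditions on $r$ hold in the limit \eqref{scal} for every value of the renormalized mass. In particular, \eqref{t1b} determines the ratio of the spectral gaps even in the two-phase region, where the gaps are expected to be exponentially small in the side of the torus (see \cite{CGW} for the continuum model). The proof of Theorem~\ref{t:1} uses only the Hessian of $H$, so an arbitrary external field may be added to \eqref{H}.

Three restrictions should be noted. We do not prove convergence from a prescribed deterministic initial datum, but only from $\nu_\eps$-typical ones. For $d=2$ we only treat on-site mobilities. Finally, the error vanishes with the bare coupling $g$, and we do not claim that it vanishes as $t\to\infty$, uniformly in the volume, for fixed $g$.

The proofs are organized as follows. In Section~\ref{sec:3} we recall the Bochner formula and reduce the first two theorems to an inequality between resolvents, of the kind familiar in periodic homogenization \cite{BS}. Theorem~\ref{t:1} is proven in Section~\ref{sec:4}, by combining the uncertainty principle with Stein's method \cite{St}. A general mobility gives a non-gradient system and requires correctors. It is treated in Section~\ref{sec:5} by the method of oscillating test functions \cite{JKO}, together with a local equilibrium argument inspired by \cite{GPV}. The correctors are constructed in Appendix~\ref{app:a}, through an analogue of the characterization of closed forms of Varadhan and Quastel \cite{V,Q}. Theorem~\ref{t:3} is deduced in Section~\ref{sec:6}, the only place where results on singular equations are used.

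\section{Vector fields and resolvents}
\label{sec:3}

A vector field is an element $\omega=(\omega_x)_{x\in\Lambda}$ of $L^2(\nu;\bb R^\Lambda)$. Given a scalar function $b$ on $\bb R^{\bb Z^d}$, we denote by $b\,\omega$ the vector field $(b(\tau_x\varphi)\omega_x)_x$, and a function of one real variable is understood to be evaluated at $\varphi_0$. For instance, $(V''\omega)_x=V''(\varphi_x)\omega_x$. We set
\[
\|D\omega\|^2=\sum_{x,y}\bb E(\partial_y\omega_x)^2\,,\quad
\|\nabla\omega\|^2=\bb E|\nabla\omega|^2\,,\quad
\|\curl\omega\|^2=\frac12\sum_{x,y}\bb E(\partial_x\omega_y-\partial_y\omega_x)^2\,.
\]
Note that $D$ acts on the configuration, while $\nabla$ acts on the index $x$. For $\omega\in C_c^\infty$, the commutation relation $[\partial_x,\partial_y^*]=\partial_x\partial_yH$ gives
\[
\|D^*\omega\|^2=\sum_{x,y}\bb E\big[\partial_y\omega_x\,\partial_x\omega_y\big]+\|\nabla\omega\|^2+\langle\omega,V''\omega\rangle\;,
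\]
which is equivalent to the Bochner formula
\begin{equation}
\label{boch}
\mc Q(\omega):=\|D^*\omega\|^2+\|\curl\omega\|^2=\|D\omega\|^2+\|\nabla\omega\|^2+\langle\omega,V''\omega\rangle\;.
\end{equation}
Let $\ms D$ be the closure of the $C_c^\infty$ vector fields in the norm $(\|\omega\|^2+\mc Q(\omega))^{1/2}$. Since $V''$ is bounded below, \eqref{boch} extends to $\ms D$. Since $C_c^\infty$ is a core for $A$, for every $F$ in the domain of $A$ we have $DF\in\ms D$ and $\mc Q(DF)=\|AF\|^2$.

Given a mobility $a$, a constant $\bar a\in[\kappa,\kappa^{-1}]$, and $\lambda>0$, let
\[
R=(\lambda+A_a)^{-1}\;,\qquad\bar R=(\lambda+\bar aA)^{-1}\;.
\]
By ellipticity, $0\le R\le\kappa^{-2}\bar R$.

\begin{lemma}
\label{l:res}
Let $s\in(0,1)$ and $t_0>0$. Assume that, for all $\lambda>0$ and $f\in L^2(\nu)$,
\begin{equation}
\label{res}
\big|\langle f,(R-\bar R)f\rangle\big|\le s\,\langle f,\bar Rf\rangle+t_0\|f\|^2\;.
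\end{equation}
Then, with a universal constant $C$, for all $t>0$ and $n\ge1$,
\[
\big\|e^{-tA_a}-e^{-\bar atA}\big\|\le C\Big(s+\frac{t_0}t\Big)\;,\qquad
\Big|\frac{\bar a\lambda_n(A)}{\lambda_n(A_a)}-1\Big|\le s+t_0\,\bar a\lambda_n(A)\;.
\]
\end{lemma}

\begin{proof}
Take $\lambda=1/t$. The self-adjoint operators $X=\lambda R$ and $\bar X=\lambda\bar R$ have spectrum in $[0,1]$, and $\|X-\bar X\|\le s+t_0/t$. Choose $\psi\in C_c^\infty(\bb R)$ with $\psi(u)=e^{1-1/u}$ on $(0,1]$. Then $e^{-tA_a}=\psi(X)$ and $e^{-\bar atA}=\psi(\bar X)$. The first bound follows from Fourier inversion and the inequality $\|e^{\rmi\xi X}-e^{\rmi\xi\bar X}\|\le|\xi|\,\|X-\bar X\|$.

Next, \eqref{res} reads $(1-s)\bar R-t_0\le R\le(1+s)\bar R+t_0$. By the min-max principle,
\[
\Big|\frac1{\lambda+\lambda_n(A_a)}-\frac1{\lambda+\bar a\lambda_n(A)}\Big|\le\frac s{\lambda+\bar a\lambda_n(A)}+t_0\;,
\]
and the second bound follows by letting $\lambda\to0$.
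\end{proof}

\section{On-site mobilities}
\label{sec:4}

In this section we prove Theorem~\ref{t:1}, whose hypotheses are in force throughout. The constants $C$ depend only on $d$ and $\kappa$, and $\delta_*$ is taken small enough. All vector fields are in $C_c^\infty$.

Let $z=\varphi_0/\sqrt\rho$. Then $V''\ge3\theta(z^2-1)-\delta\theta$, and \eqref{boch} yields
\begin{equation}
\label{b2}
\|D\omega\|^2+3\theta\|z\omega\|^2\le\mc Q(\omega)+(3+\delta)\theta\|\omega\|^2\;.
\end{equation}
We shall show that the second term on the left compensates the last one on the right. To this end we approximate the multiplication by $z$ with a local divergence.

Let $\mu=\theta/\delta^2$, let $G^\Lambda_\mu$ be the kernel of $(\mu-\Delta)^{-1}$ on $\Lambda$, and set $k=\sqrt\rho\,G^\Lambda_\mu/G^\Lambda_\mu(0)$. We claim that
\begin{equation}
\label{k}
k_0=\sqrt\rho\;,\qquad|\nabla k|^2+\mu|k|^2\le1+C\delta\;,\qquad|k|^2\le2\delta^2/\theta\;.
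\end{equation}
Indeed, $|\nabla k|^2+\mu|k|^2=\rho/G^\Lambda_\mu(0)\le\rho/G_\mu(0)$, because $G^\Lambda_\mu$ is the periodization of the positive kernel $G_\mu$. If $d\ge3$, then $\mu\le\rho\delta^2$, and the Fourier representation gives $G(0)-G_\mu(0)\le C\sqrt\mu\le C\delta$. If $d=2$, then $\mu\le g\log^3(1/g)$, and therefore
\[
G_\mu(0)\ge\frac1{4\pi^2}\int_{|\xi|\le\pi}\frac{\rmd\xi}{\mu+|\xi|^2}\ge\frac1{4\pi}\log\frac1\mu\ge\rho\,(1-3\delta_g)\;.
\]
This proves the second relation in \eqref{k}, and the third follows from it. We define
\[
(\mc T\omega)_x=\sum_yk_{y-x}\,\partial_y^*\omega_y\;.
\]

\begin{lemma}
\label{l:T}
For all vector fields $\omega,\omega'$ and every bounded Lipschitz $\psi\colon\bb R\to\bb R$,
\begin{gather}
\label{T1}
\|\mc T\omega\|^2\le|k|^2\mc Q(\omega)+|\nabla k|^2\|\omega\|^2\;,\\
\label{T2}
\big|\langle\mc T\omega,\psi(z)\omega'\rangle-\langle\omega,\psi'(z)\omega'\rangle\big|\le\|\psi\|_\infty\,|k|\,\|\omega\|\,\|D\omega'\|\;.
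\end{gather}
\end{lemma}

\begin{proof}
The first bound is a version of the IMS localization formula. Let $\omega^x$ be the vector field $\omega^x_y=k_{y-x}\omega_y$. Then $(\mc T\omega)_x=D^*\omega^x$, so that $\|\mc T\omega\|^2\le\sum_x\mc Q(\omega^x)$. We evaluate the sum by the last expression in \eqref{boch}. Its first and third terms give $|k|^2\|D\omega\|^2$ and $|k|^2\langle\omega,V''\omega\rangle$. For the second one, if $e$ is a coordinate vector,
\[
\sum_x(\omega^x_{y+e}-\omega^x_y)^2=|k|^2(\omega_{y+e}-\omega_y)^2+\omega_y\omega_{y+e}\sum_x(k_{x+e}-k_x)^2\;.
\]
Summing over $y$ and $e$, and using $\sum_y\omega_y\omega_{y+e}\le|\omega|^2$, we get \eqref{T1}.

Since $k_0=\sqrt\rho$, an integration by parts gives
\[
\langle\mc T\omega,\psi(z)\omega'\rangle=\langle\omega,\psi'(z)\omega'\rangle+\sum_{x,y}k_{y-x}\,\bb E\big[\omega_y\,\psi(\varphi_x/\sqrt\rho)\,\partial_y\omega'_x\big]\;,
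\]
and \eqref{T2} follows from the Cauchy-Schwarz inequality.
\end{proof}

\begin{proposition}[Uncertainty principle]
\label{p:up}
For every vector field $\omega$,
\begin{equation}
\label{up}
\|D\omega\|^2+\theta\,\|\mc T\omega-z\omega\|^2\le(1+C\delta)\,\mc Q(\omega)+C\delta\theta\,\|\omega\|^2\;.
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi(z)$ be the truncation of $z$ at the levels $\pm\delta^{-1/2}$. Then $\psi'(z)\ge1-\delta z^2$ and $\psi(z)^2+(z-\psi(z))^2\le z^2$. By \eqref{T2} and Young's inequality, recalling that $(\delta\mu)^{-1}=\delta/\theta$,
\[
-2\langle\mc T\omega,\psi(z)\omega\rangle\le-2\|\omega\|^2+2\delta\|z\omega\|^2+\mu|k|^2\|\omega\|^2+\frac\delta\theta\|D\omega\|^2\;.
\]
Combining this bound with \eqref{T1} and \eqref{k} we obtain
\[
\begin{split}
\frac12\|\mc T\omega-z\omega\|^2&\le\|\mc T\omega-\psi(z)\omega\|^2+\|(z-\psi(z))\omega\|^2\\
&\le\|\mc T\omega\|^2-2\langle\mc T\omega,\psi(z)\omega\rangle+\|z\omega\|^2\\
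&\le\frac{2\delta^2}\theta\mc Q(\omega)+\frac\delta\theta\|D\omega\|^2+(1+2\delta)\|z\omega\|^2-(1-C\delta)\|\omega\|^2\;.
\end{split}
\]
We multiply by $3\theta$ and estimate $3\theta\|z\omega\|^2$ by \eqref{b2}. The terms $\pm3\theta\|\omega\|^2$ cancel, and we are left with
\[
(1-\delta)\|D\omega\|^2+\frac32\theta\|\mc T\omega-z\omega\|^2\le(1+2\delta+6\delta^2)\mc Q(\omega)+C\delta\theta\|\omega\|^2\;.
\]
Since $\mc Q\ge0$, this implies \eqref{up}.
\end{proof}

In the next two lemmata we use the norm $[\omega]=\big(\delta\|\omega\|^2+\theta^{-1}\mc Q(\omega)\big)^{1/2}$.

\begin{lemma}[Averaging]
\label{l:av}
Let $b\colon\bb R\to\bb R$ be bounded and continuous, with $\mathbf E\,b(Z)=0$. Then
\[
\big|\langle\omega,b(z)\omega'\rangle\big|\le C\|b\|_\infty\big([\omega]\,\|\omega'\|+\|\omega\|\,[\omega']\big)\;.
\]
\end{lemma}

\begin{proof}
The function $\psi(z)=e^{z^2/2}\int_{-\infty}^zb(u)e^{-u^2/2}\,\rmd u$ solves Stein's equation $\psi'-z\psi=b$. As $b$ has Gaussian mean zero, both $\psi$ and $z\psi$ are bounded by $C\|b\|_\infty$. Hence, by \eqref{T2},
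\[
\big|\langle\omega,b(z)\omega'\rangle\big|\le\big|\langle\mc T\omega-z\omega,\psi(z)\omega'\rangle\big|+\|\psi\|_\infty|k|\,\|\omega\|\,\|D\omega'\|\;.
\]
By \eqref{up} and \eqref{k}, $\|\mc T\omega-z\omega\|\le C[\omega]$ and $|k|\,\|D\omega'\|\le C[\omega']$.
\end{proof}

The gradient of a slow mode of $A_\sigma$ oscillates at the lattice scale, but its flux does not.

\begin{lemma}[Regularity of the flux]
\label{l:flux}
Let $F\in C_c^\infty$ and $J=\sigma DF$. Then
\[
[J]\le C\big(\sqrt\delta\,\|DF\|+\theta^{-1/2}\|A_\sigma F\|\big)\;.
\]
\end{lemma}

\begin{proof}
For $x\ne y$ we have
\[
\partial_yJ_x\,\partial_xJ_y=\sigma(\varphi_x)\sigma(\varphi_y)(\partial_x\partial_yF)^2\ge\kappa^2(\partial_yJ_x)^2\;,
\]
and the resulting inequality is trivial for $x=y$. Therefore $\|\curl J\|^2\le(1-\kappa^2)\|DJ\|^2$. Since $D^*J=A_\sigma F$, Proposition~\ref{p:up} gives
\[
\mc Q(J)\le\|A_\sigma F\|^2+(1-\kappa^2)(1+C\delta)\mc Q(J)+C\delta\theta\|J\|^2\;.
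\]
For $\delta_*$ small, the coefficient of $\mc Q(J)$ on the right is at most $1-\kappa^2/2$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}]
Let $F,U\in C_c^\infty$, $J=\sigma DF$, and $\bar J=\bar\sigma DU$. Then
\[
\langle F,\bar\sigma AU\rangle-\langle A_\sigma F,U\rangle=\langle DF,(\bar\sigma-\sigma)DU\rangle=\big\langle J,(\sigma^{-1}-\bar\sigma^{-1})\bar J\big\rangle\;.
\]
By the definition of $\bar\sigma$, Lemma~\ref{l:av} applies to $b(z)=1/\sigma(\sqrt\rho\,z)-1/\bar\sigma$. Using Lemma~\ref{l:flux} for both $\sigma$ and $\bar\sigma$, we deduce that
\[
\begin{split}
\big|\langle F,\bar\sigma AU\rangle-\langle A_\sigma F,U\rangle\big|&\le C\sqrt\delta\,\|DF\|\,\|DU\|\\
&\quad+C\theta^{-1/2}\big(\|A_\sigma F\|\,\|DU\|+\|DF\|\,\|AU\|\big)\;.
\end{split}
\]
By density, this holds for $F$ and $U$ in the domains of $A_\sigma$ and $A$, respectively.

We choose $F=Rf$ and $U=\bar Rf$, with $\bar a=\bar\sigma$. The left-hand side is then $|\langle f,(R-\bar R)f\rangle|$. Moreover, $\|DF\|^2+\|DU\|^2\le C\langle f,\bar Rf\rangle$ and $\|A_\sigma F\|+\|AU\|\le C\|f\|$. By Young's inequality, for every $h\ge\sqrt\delta$,
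\[
\big|\langle f,(R-\bar R)f\rangle\big|\le Ch\,\langle f,\bar Rf\rangle+\frac C{h\theta}\|f\|^2\;.
\]
We apply Lemma~\ref{l:res} with $h^2=\delta+(\theta t)^{-1}$ to get \eqref{t1a}, and with $h^2=\delta+\lambda_n(A)/\theta$ to get \eqref{t1b}. If $Ch\ge1$ the lemma is not needed, as the left-hand sides of \eqref{t1a} and \eqref{t1b} are bounded by a constant depending only on $\kappa$.
\end{proof}

\section{Mobility matrices of finite range}
\label{sec:5}

In this section we prove Theorem~\ref{t:2}, so that $d\ge3$ and Assumption~\ref{a:1} holds. We consider a sequence of parameters such that
\begin{equation}
\label{seq}
g_n\to0\;,\qquad r_n=o(g_n)\;,\qquad N_n\to\infty\;,
\end{equation}
and we usually drop the index $n$. A sequence of vector fields $\omega\in\ms D$ is called \emph{slow} if $\|\omega\|$ is bounded and $\mc Q(\omega)=o(g)$. The slow sequences form a vector space.

\begin{lemma}[Local equilibrium]
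\label{l:le}
Let $\omega,\omega'$ be slow and let $b$ be a bounded continuous cylinder function. Then
\[
\|D\omega\|^2+\|\nabla\omega\|^2=o(g)\;,\qquad\langle\omega,b\,\omega'\rangle-\gamma(b)\langle\omega,\omega'\rangle\to0\;.
\]
\end{lemma}

\begin{proof}
By polarization we may take $\omega'=\omega$. Along a subsequence on which $\|\omega\|\to0$ both claims are immediate, since $V''\ge-Cg$. We may therefore assume $\|\omega\|=1$, so that $\pi_n(b)=\langle\omega,b\,\omega\rangle$ defines a probability on $\bb R^{\bb Z^d}$. By \eqref{boch},
\begin{equation}
\label{le1}
\|D\omega\|^2+\|\nabla\omega\|^2+g\,\pi_n\big(W''(\varphi_0)\big)=o(g)\;.
\end{equation}
The lower bound on $W''$ then shows that $\pi_n(\varphi_0^2)$ is bounded and that $\|D\omega\|$ and $\|\nabla\omega\|$ vanish. Moreover, $|\pi_n(b\circ\tau_e)-\pi_n(b)|\le2\|b\|_\infty\|\nabla\omega\|$ when $|e|=1$. Hence $(\pi_n)$ is tight, and each cluster point $\pi$ is translation invariant. By Fatou's lemma and \eqref{le1},
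\begin{equation}
\label{le2}
\pi(\varphi_0^2)<\infty\;,\qquad\pi\big(W''(\varphi_0)\big)\le0\;.
\end{equation}

Let $b$ be a $C_c^\infty$ function of a finite set of coordinates which contains the origin and its neighbors. For large $n$, an integration by parts gives
\[
\pi_n\Big(b\,\big[-(\Delta\varphi)_0+V'(\varphi_0)\big]\Big)-\pi_n(\partial_0b)=2\sum_x\bb E\big[b(\tau_x\varphi)\,\omega_x\,\partial_x\omega_x\big]\;.
\]
The right-hand side vanishes with $\|D\omega\|$, and $V'\to0$ locally uniformly. Passing to the limit, and then using cutoffs and translation invariance, we get
\begin{equation}
\label{le3}
-\pi\big(b\,(\Delta\varphi)_x\big)=\pi(\partial_xb)\;,\qquad x\in\bb Z^d\;,
\end{equation}
for every smooth cylinder function $b$ which is bounded together with its derivatives.

For finitely supported $u\colon\bb Z^d\to\bb R$, set $\Xi(u)=e^{u\cdot Gu/2}\,\pi(e^{\rmi u\cdot\varphi})$. By \eqref{le3}, $\frac{\rmd}{\rmd t}\Xi(u+t\Delta v)=0$ for each finitely supported $v$. In particular, $\Xi(u)=\Xi(P^\ell u)$ for all $\ell\in\bb N$, where $P=\mathrm{Id}+\Delta/(4d)$. We now let $\ell\to\infty$. Since $d\ge3$, we have $P^\ell u\cdot GP^\ell u\to0$. By the spectral theorem, $(P^\ell\varphi)_x$ converges in $L^2(\pi)$ to a translation invariant random variable $c$, which does not depend on $x$. Therefore
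\[
\pi(e^{\rmi u\cdot\varphi})=e^{-u\cdot Gu/2}\,\pi\big(e^{\rmi c\sum_xu_x}\big)\;.
\]
In other words, $\pi$ is the law of the Gaussian free field plus an independent random constant. By \eqref{le2} and item (2) of Assumption~\ref{a:1}, this constant is zero.

We have shown that $\pi_n\to\gamma$ weakly, which is the second claim. It implies $\varliminf_n\pi_n(W''(\varphi_0))\ge\gamma(W''(\varphi_0))=0$, and the first claim follows from \eqref{le1}.
\end{proof}

We next introduce the correctors. Let $\tilde\partial_y^*=-\partial_y-(\Delta\varphi)_y$ be the adjoint of $\partial_y$ in $L^2(\gamma)$. A \emph{stream} is a family $S=(S_{xy})_{x,y\in\bb Z^d}$ of smooth cylinder functions such that $S_{xy}=-S_{yx}=S_{0,y-x}\circ\tau_x$, with $S_{0y}=0$ for all but finitely many $y$. It is \emph{admissible} if each $S_{xy}$ is bounded together with its derivatives, and vanishes as soon as $|\varphi_{x'}|$ exceeds some constant at a site $x'$ within distance one of $\{x,y\}$. We set
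\[
v_S=\sum_y\tilde\partial_y^*S_{y0}\;,\qquad\mc Aw=\sum_ya_{0y}\,(w\circ\tau_y)\;.
\]
If $S$ is admissible, then $v_S$ is bounded. The following lemma is proven in Appendix~\ref{app:a}.

\begin{lemma}
\label{l:cor}
For each $h>0$ there exist $p\in\ms C$ and an admissible stream $S$ such that $\gamma(w_p)=1$ and $\|\mc Aw_p-\bar a-v_S\|_{L^2(\gamma)}\le h$.
\end{lemma}

\begin{proposition}
\label{p:res}
For each $s\in(0,1)$ there exists $\delta>0$ such that \eqref{res} holds with $t_0=1/(\delta g)$ whenever $g\le\delta$, $|r|\le\delta g$, and $N\ge1/\delta$.
\end{proposition}

\begin{proof}
Suppose that the statement fails for some $s$. Then there are $\delta_n\to0$, a sequence of parameters as in \eqref{seq}, and sequences $\lambda>0$ and $f\in L^2(\nu)$, such that
\begin{equation}
\label{contr}
\langle f,\bar Rf\rangle=1\;,\qquad\big|\langle f,(R-\bar R)f\rangle\big|>s+\frac{\|f\|^2}{\delta_ng}\;.
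\end{equation}
By density, we may assume that $U=\bar Rf$ belongs to $C_c^\infty$. Let $F=Rf$ and $\omega=DU$. Then
\begin{equation}
\label{en}
\lambda\|U\|^2+\bar a\|\omega\|^2=1\;,\qquad\lambda\|F\|^2+\kappa\|DF\|^2\le\langle f,Rf\rangle\le\kappa^{-2}\;.
\end{equation}
In particular, \eqref{contr} forces $\|f\|^2=o(g)$. It follows that $\lambda\le\|f\|^2=o(g)$ and $\mc Q(\omega)=\|AU\|^2\le\bar a^{-2}\|f\|^2=o(g)$. Hence $\omega$ is slow.

Fix $h>0$, let $p$ and $S$ be as in Lemma~\ref{l:cor}, and write $w=w_p$. Below, $o(1)$ also denotes vector fields whose norm vanishes as $n\to\infty$ with $h$ fixed.

\smallskip\noindent
\emph{Step 1. The field $w\,\omega$ is almost a gradient.} Let $\eta_x=\sum_y\partial_x(p\circ\tau_y)\,\omega_y$. Since $w\circ\tau_x=\sum_y\partial_x(p\circ\tau_y)$, we have $\|\eta-w\,\omega\|\le C_h\|\nabla\omega\|\to0$. The second derivatives of $p$ cancel in the curl of $\eta$,
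\[
\partial_{x'}\eta_x-\partial_x\eta_{x'}=\sum_y\big[\partial_x(p\circ\tau_y)\,\partial_{x'}\omega_y-\partial_{x'}(p\circ\tau_y)\,\partial_x\omega_y\big]\;.
\]
Thus $\|\curl\eta\|^2\le C_h\|D\omega\|^2=o(g)$, by Lemma~\ref{l:le}. Define
\[
\chi=(\lambda+A)^{-1}D^*(\eta-\omega)\;,\qquad\zeta=\eta-\omega-D\chi\in\ms D\;.
\]
Then $D^*\zeta=\lambda\chi$ and $\curl\zeta=\curl\eta$. The first identity gives
\begin{equation}
\label{zeta}
\|\zeta\|^2+\lambda\|\chi\|^2=\langle\zeta,\eta-\omega\rangle\;,
\end{equation}
so that $\|\zeta\|$ and $\lambda\|\chi\|^2$ are bounded. Consequently, $\mc Q(\zeta)=\lambda^2\|\chi\|^2+\|\curl\eta\|^2=o(g)$, and $\zeta$ is slow. As $\gamma(w-1)=0$, Lemma~\ref{l:le} shows that the right-hand side of \eqref{zeta}, which equals $\langle\zeta,(w-1)\omega\rangle+o(1)$, vanishes. We conclude that
\begin{equation}
\label{s1}
\lambda\|\chi\|^2\to0\;,\qquad D(U+\chi)=w\,\omega+o(1)\;.
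\end{equation}

\smallskip\noindent
\emph{Step 2. The field $v_S\,\omega$ is almost divergence free.} Let $\Omega_{xy}=\frac12S_{xy}(\omega_x+\omega_y)$ and $Y_x=\sum_y\partial_y^*\Omega_{yx}$. Since $\Omega$ is antisymmetric and the operators $\partial_x^*$ commute, $D^*Y=0$. As $\partial_y^*=\tilde\partial_y^*+V'(\varphi_y)$,
\[
Y_x-(v_S\,\omega)_x=\frac12\sum_y\Big[(\tilde\partial_y^*S_{yx})(\omega_y-\omega_x)+S_{yx}\big(V'(\varphi_y)-\partial_y\big)(\omega_x+\omega_y)\Big]\;.
\]
By admissibility, $\tilde\partial_y^*S_{yx}$ is bounded and $S_{yx}V'(\varphi_y)\to0$ uniformly. Since $\|\nabla\omega\|$ and $\|D\omega\|$ vanish, $Y=v_S\,\omega+o(1)$.

\smallskip\noindent
\emph{Step 3. Conclusion.} The matrix $a$ has finite range and $\|\nabla\omega\|\to0$, so $a(w\,\omega)=(\mc Aw)\,\omega+o(1)$. By the previous steps,
\[
aD(U+\chi)-\bar a\,\omega-Y=(\mc Aw-\bar a-v_S)\,\omega+o(1)\;.
\]
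Applying Lemma~\ref{l:le} to $b=(\mc Aw-\bar a-v_S)^2$, we see that the norm of this field is at most $h\|\omega\|+o(1)$. We test the equation for $F$ with $U+\chi$, and the equation for $U$ with $F$. Using $\langle DF,Y\rangle=0$ we get
\[
\langle f,U+\chi\rangle-\langle f,F\rangle=\lambda\langle F,\chi\rangle+\big\langle DF,\,aD(U+\chi)-\bar a\,\omega-Y\big\rangle\;.
\]
By \eqref{en} and \eqref{s1}, the absolute value of the right-hand side is at most $\kappa^{-2}h+o(1)$. Finally, testing the equation for $U$ with $\chi$,
\[
\langle f,\chi\rangle=\lambda\langle U,\chi\rangle+\bar a\langle\omega,D\chi\rangle=\bar a\langle\omega,(w-1)\omega\rangle+o(1)=o(1)\;.
\]
Therefore $|\langle f,(R-\bar R)f\rangle|\le\kappa^{-2}h+o(1)$, which contradicts \eqref{contr} if $h<\kappa^2s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:2}]
Given $s\in(0,1)$, let $\delta_1$ be provided by Proposition~\ref{p:res}, and set $\delta=s\delta_1$. By Lemma~\ref{l:res} with $t_0=1/(\delta_1g)$, both claims hold with $s$ replaced by $Cs$, where $C$ depends only on $\kappa$.
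\end{proof}

\section{The continuum limit}
\label{sec:6}

We first recall what is known for the lattice dynamics with unit mobility. The finite part of the mass is a parameter $m\in\bb R$.

For $d=3$, there are constants $m_\eps=m-3g_0c_\eps+O(\log\eps^{-1})$ with the following property. If the initial data converge in $C^\eta$, $\eta\in(-\frac23,-\frac12)$, then the lattice solutions converge to the solution of the dynamical $\Phi^4_3$ equation up to its explosion time, see \cite[Thm.~1.1]{HM} and \cite{ZZ}. This time is infinite \cite{MW3}. The measures $\nu_\eps$ are tight in $C^\eta$, see \cite{GH} and \cite[Sect.~6]{CGW}. The limiting equation has a unique invariant measure \cite{HMa,HSc}.

For $d=2$, let $\gamma_\eps$ and $\gamma_0$ be the free fields of unit mass on the discrete and on the continuous torus. One takes $m_\eps=m-3g_0\gamma_\eps(u(0)^2)=-3g_0c_\eps+O(1)$. For every $q<\infty$, the densities $\rmd\nu_\eps/\rmd\gamma_\eps$ are bounded in $L^q(\gamma_\eps)$. Moreover, $\nu_\eps$ converges weakly to the $\Phi^4_2$ measure $\nu_0$, whose density belongs to $L^q(\gamma_0)$ \cite{GRS}.

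In both cases $(\nu_\eps)$ is tight in $H^{-s'}$ for every $s'>d/2$.

\begin{proof}[Proof of Theorem~\ref{t:3}]
\emph{Step 1. Tightness.} Consider the stationary process with any mobility $\kappa\le a\le\kappa^{-1}$. Let $e$ be a smooth function with $|e|\le1$, and let $X_t$ be the integral of $e$ against $u^\eps_t$. By reversibility we have the decomposition of Lyons and Zheng \cite{LZ},
\[
X_t-X_0=\frac12M_t-\frac12\big(\hat M_T-\hat M_{T-t}\big)\;,
\]
where $M$ and $\hat M$ are the martingale parts of $X_t$ and of $X_{T-t}$ in their own filtrations. Their quadratic variations grow at rate at most $2\kappa^{-1}\eps^d\sum_xe(\eps x)^2\le2\kappa^{-1}$. By the Burkholder-Davis-Gundy inequality, $\mathbf E|X_t-X_{t'}|^4\le C|t-t'|^2$. Summing over the Fourier modes, for $d/2<s'<\bar s$ we obtain
\[
\mathbf E\,\|u^\eps_t-u^\eps_{t'}\|_{H^{-s'}}^4\le C|t-t'|^2\;.
\]
By Kolmogorov's criterion and the tightness of $(\nu_\eps)$, the stationary processes are tight in $\mc X$.

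\smallskip\noindent
\emph{Step 2. Proof of \eqref{quen}.} In the scaling \eqref{scal}, $r/\theta=O(\eps\log\eps^{-1})$ if $d=3$, and $r/\theta=O(1/\log\eps^{-1})$ if $d=2$. In both cases $|r|\le\delta_g\theta$ for small $\eps$. Moreover, $\theta t/\eps^2=g_0c_\eps t\to\infty$ for each $t>0$. Let $P^\eps_t$ and $\bar P^\eps_t$ be the semigroups of the two rescaled processes. By Theorem~\ref{t:1} in case i), and by Theorem~\ref{t:2} in case ii),
\[
\lim_{\eps\to0}\|P^\eps_t-\bar P^\eps_t\|_{L^2(\nu_\eps)\to L^2(\nu_\eps)}=0\;,\qquad t>0\;.
\]
If $\Psi=\prod_iF_i(u_{t_i})$ is a finite product with $F_i$ bounded and continuous, then \eqref{quen} follows from the Markov property, replacing one semigroup at a time.

Now let $\Psi$ be general and $h\in(0,1)$. By Step 1, there is a compact set $\mc K\subset\mc X$ which has probability at least $1-h$ for both stationary processes. By the Stone-Weierstrass theorem, there is a linear combination $\Psi'$ of such products with $|\Psi-\Psi'|\le h$ on $\mc K$ and $\|\Psi'\|_\infty\le\|\Psi\|_\infty+1$. By Jensen's inequality, the $L^2(\nu_\eps)$ norms of $\mathbf E^\eps_u(\Psi-\Psi')$ and $\bar{\mathbf E}^\eps_u(\Psi-\Psi')$ are at most $C_\Psi\sqrt h$. This proves \eqref{quen}.

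\smallskip\noindent
\emph{Step 3. Identification of the limit.} A constant mobility amounts to a linear time change. In view of \eqref{quen}, it remains to check that every cluster point $\Phi'$ of the stationary processes with unit mobility has the law of $\Phi$.

For $d=3$, by Skorokhod's representation we may assume that, along a subsequence, the initial data converge almost surely in $C^\eta$. By the results recalled above, $\Phi'$ solves the dynamical $\Phi^4_3$ equation. It is stationary, and the invariant measure is unique, so it has the law of $\Phi$.

For $d=2$, the one-time marginals of $\Phi'$ are $\nu_0$. Let $e$ be smooth and let $\imath_\ell$ be a mollifier at scale $\ell$. By Wick's theorem, the integral of $\wick{u^3}-\wick{(\imath_\ell*u)^3}$ against $e$ vanishes in $L^2(\gamma_\eps)$, hence in $L^1(\nu_\eps)$, as first $\eps\to0$ and then $\ell\to0$. The mollified functional is continuous on $H^{-\bar s}$. By stationarity, we can thus pass to the limit in the time integral of the drift, and obtain
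\[
\rmd\Phi'=\big(\Delta\Phi'-m\Phi'-g_0\wick{\Phi'^3}\big)\,\rmd t+\sqrt2\,\rmd\alpha
\]
for some cylindrical Wiener process $\alpha$. We conclude as in \cite{RZZ}. Let $X$ be a stationary Ornstein-Uhlenbeck process of unit mass driven by $\alpha$, and let $v=\Phi'-X$. For small $\eta>0$, the moments of $\wick{\Phi_t'^3}$ in $C^{-\eta}$ are finite and constant in time. By Duhamel's formula, $t^{3\eta/2}\|v_t\|_{C^{2\eta}}$ is almost surely bounded on $(0,T]$. We can therefore remove the mollification in the binomial formula, and get
\[
\wick{\Phi'^3}=v^3+3v^2X+3v\,\wick{X^2}+\wick{X^3}\;.
\]
Hence $v$ solves the shifted equation of \cite{DD}, whose solution is unique in this class, and $\Phi'$ has the law of $\Phi$.
\end{proof}

\appendix

\section{Construction of the correctors}
\label{app:a}

In this appendix we prove Lemma~\ref{l:cor}. Let $\ms G$ be the closure in $L^2(\gamma)$ of $\{w_p\colon p\in\ms C\}$, and let $\ms S$ be the closure of $\{v_S\colon S\text{ admissible}\}$. The choice $p=\varphi_0$ shows that $1\in\ms G$. By multiplying with cutoff functions, we see that $w_p\in\ms G$ for every cylinder polynomial $p$, and that $v_S\in\ms S$ for every polynomial stream $S$. For the latter, one multiplies $S_{xy}$ by $(b\circ\tau_x)(b\circ\tau_y)$, where $b$ is a cutoff in the coordinates of a large box.

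\begin{lemma}
\label{l:hodge}
The space $L^2(\gamma)$ is the orthogonal sum of $\ms G$ and $\ms S$.
\end{lemma}

\begin{proof}
Given $p\in\ms C$, let $B_{xy}=\sum_{x'}\partial_x\partial_y(p\circ\tau_{x'})$, which is symmetric and translation covariant. If $S$ is admissible, then $\gamma(w_pv_S)=\sum_y\gamma(B_{y0}S_{y0})$. By translation invariance and antisymmetry,
\[
\gamma(B_{y0}S_{y0})=\gamma(B_{0,-y}S_{0,-y})=-\gamma(B_{-y,0}S_{-y,0})\;.
\]
The sum over $y$ thus vanishes, and $\ms G\perp\ms S$.

Suppose now that $\xi\in L^2(\gamma)$ is orthogonal to both spaces. Given a cylinder polynomial $q$, let
\[
p=\tilde\partial_0^*q\;,\qquad S_{xy}=\partial_x(q\circ\tau_y)-\partial_y(q\circ\tau_x)\;.
\]
Since $p\circ\tau_y=\tilde\partial_y^*(q\circ\tau_y)$ and $[\partial_0,\tilde\partial_y^*]=-\Delta_{0y}$, we have
\begin{equation}
\label{weitz}
w_p+v_S=\sum_y\tilde\partial_y^*\partial_yq-\sum_{|y|=1}(q\circ\tau_y-q)\;.
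\end{equation}
We choose the Wick monomial $q=\wick{\varphi_{x_1}\cdots\varphi_{x_n}}$, with $n\ge1$. As $G$ is the inverse of $-\Delta$, the first sum in \eqref{weitz} equals $-\sum_i\Delta_{x_i}q$. The orthogonality of $\xi$ to \eqref{weitz} means that $K(x_1,\dots,x_n)=\gamma(\xi q)$ satisfies
\[
\sum_{i=1}^n\Delta_{x_i}K+\sum_{|y|=1}\big[K(x_1+y,\dots,x_n+y)-K(x_1,\dots,x_n)\big]=0\;.
\]
Thus $K$ is harmonic for an irreducible random walk on $\bb Z^{dn}$. The monomials $q$ are bounded in $L^2(\gamma)$, and $G(x)\to0$ as $|x|\to\infty$. By Wick's theorem, they converge weakly to zero as $\max_i|x_i|\to\infty$. Hence $K$ vanishes at infinity, and $K=0$ by the maximum principle. Since $\xi$ is also orthogonal to $1\in\ms G$, it is orthogonal to all polynomials, so $\xi=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:cor}]
By translation invariance, the operator $\mc A$ is symmetric on $L^2(\gamma)$. Apply the bounds $\kappa\le a\le\kappa^{-1}$ to the vector $(w\circ\tau_x)_x$ restricted to a cube, take the expectation, divide by the volume, and let the cube invade $\bb Z^d$. This gives $\kappa\le\mc A\le\kappa^{-1}$.

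Formula \eqref{gk} can be written as
\[
\bar a=\min\{\gamma(w\,\mc Aw)\colon w\in\ms G,\ \gamma(w)=1\}\;,
\]
and in particular $\bar a\in[\kappa,\kappa^{-1}]$. Let $w_*$ be the minimizer. For each $w\in\ms G$, the function $w-\gamma(w)w_*$ is an allowed variation, whence $\gamma(w\,\mc Aw_*)=\bar a\,\gamma(w)$. This means that $\mc Aw_*-\bar a$ is orthogonal to $\ms G$, so it belongs to $\ms S$ by Lemma~\ref{l:hodge}. It suffices to approximate $w_*$ by some $w_p$ with $\gamma(w_p)=1$, and $\mc Aw_*-\bar a$ by some $v_S$.
\end{proof}

\end{document}
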